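\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}

\title{The Lorentzian scaling limit of causal triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
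\maketitle

\begin{abstract}
Large two-dimensional causal dynamical triangulations collapse to a line when they are viewed as metric spaces. We prove that as Lorentzian spaces they have a non-degenerate scaling limit. The causal order, proper time and volume of a uniform causal gluing of Minkowski triangles converge jointly to those of a random surface, which we call the \emph{Brownian spacetime}. Its light rays form two coalescing flows on the circle, driven by the same noise with opposite drifts, and its order determines its topology. The speed of light stays finite in the limit, but time dilation disappears: the proper time between two chronologically related points is proportional to their height difference. We also show that all critical hard multimer models with finite variance have the same limiting order, that of a Brownian spacetime. In these models two uniform vertices are causally related with probability tending to $1/2$.
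\end{abstract}

\section{Introduction}

\subsection{Scaling limits of random surfaces}

Uniform triangulations and quadrangulations of the sphere converge, after rescaling their graph distances, to the Brownian map. This theorem of Le Gall \cite{LG} and Miermont \cite{Mi}, together with its counterpart for maps with large faces \cite{CMR}, provides two-dimensional Euclidean quantum gravity with actual random spaces. The purpose of this paper is to find the corresponding space for the standard lattice model of \emph{Lorentzian} quantum gravity.

\subsection{Causal triangulations}

Causal dynamical triangulations (CDT) were introduced by Ambj{\o}rn and Loll \cite{AL}. They are stacks of cycles, called slices, with one layer of triangles between consecutive slices. The lengths of the slices have a diffusion limit \cite{AL,SYZ}, and the volume growth exponent and spectral dimension both equal two \cite{DJW,CHN}. The graph distance, however, does not have a two-dimensional limit. Curien, Hutchcroft and Nachmias \cite{CHN} proved that horizontal distances are negligible compared with vertical ones, so that the infinite model rescales to a half-line.

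Bj\"ornberg, Curien and Stef\'ansson \cite{BCS} got around this collapse by changing the model. They considered the hard multimer model of Di Francesco and Guitter \cite{DG} with heavy-tailed face degrees of index $\alpha\in(1,2)$. The large faces then act as barriers, and the maps converge to the stable shredded spheres. In the finite variance case, which contains CDT itself, they expect the limit to be a segment. To our knowledge, no two-dimensional scaling limit of CDT has been obtained so far.

Here we keep the model and change the structure that is passed to the limit. A causal triangulation is by definition a gluing of flat Minkowski triangles. It therefore has light cones and a proper time, and we show that these converge.

\subsection{The Lorentzian model and its scaling limit}

Fix $H\geq1/2$ and equip the $(h,z)$-plane with the form $H^2dh^2-dz^2$. The \emph{up triangle} has vertices $(0,\pm\frac12)$ and $(1,0)$, and the \emph{down triangle} is its image under $h\mapsto1-h$. The side of constant height is the \emph{base} and the opposite vertex is the \emph{apex}. The other two sides have squared proper time $H^2-\frac14$. Thus $H=\sqrt5/2$ is the equilateral choice of \cite{AL}, while $H=1/2$ makes these sides lightlike.

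Let $(\ell_j)$ be positive integers indexed by a finite interval of $\Z$. A causal triangulation with these lengths consists of cycles of $\ell_j$ edges, the \emph{slices}, where slices $j$ and $j+1$ are joined by a cyclic \emph{strip} of $\ell_j$ up triangles and $\ell_{j+1}$ down triangles. It is rooted at a vertex of its first slice.

A \emph{causal curve} is a finite concatenation of segments, each contained in a closed triangle, along which $h$ increases and $|dz|\leq H\,dh$. Its \emph{proper time} is $\int\sqrt{H^2dh^2-dz^2}$. We write $x\preceq y$ if $x=y$ or some causal curve goes from $x$ to $y$. The \emph{time separation} from $x$ to $y$ is the supremum of the proper times of these curves, and is zero if there are none. It is the Lorentzian analogue of the distance.

Let $r$ tend to infinity along a sequence. For each $r$, let $\cT_r$ be uniform among the rooted causal triangulations with given lengths $\ell_j=\ell_j^{(r)}$. We denote its order by $\preceq_r$ and its time separation by $\tau_r$. The measure $\vol_r$ spreads mass $1/(2r^2)$ uniformly on each triangle. Our only assumption is that, for an open interval $I$ and a continuous function $L:I\to(0,\infty)$,
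\begin{equation}\label{eq:profile}
r^{-1}\ell_{\lfloor rt\rfloor}\longrightarrow L(t)\qquad\text{locally uniformly in }t\in I.
\end{equation}

We draw $\cT_r$ on the cylinder $\R\times\T$, where $\T=\R/\Z$, and write points as $x=(t_x,\theta_x)$. Slice $j$ is placed at time $j/r$ with equally spaced vertices, and the triangles are drawn affinely. For an edge $e$ of a slice, let $\Delta_e\in\R$ be the angular displacement from the midpoint of $e$ to the apex of the up triangle with base $e$. The twist of each strip is fixed by requiring that
\begin{equation}\label{eq:gauge}
\sum_{e\in\text{slice }j}\Delta_e=0,
\end{equation}
and the whole picture is rotated by a uniform angle.

The limit $\M_c(L)$ is defined in Section \ref{sec:def}. It is the cylinder $I\times\T$ with the measure $\vol=L(t)\,dt\,d\theta$ and a random open transitive relation $\ll$, which depends on a speed of light $c$. Its time separation is
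\begin{equation}\label{eq:tau}
\tau(x,y)=(t_y-t_x)\,\one_{x\ll y}.
\end{equation}
Let $\cN$ be the boundary of $\{(x,y):x\ll y\}$. This is the set of lightlike pairs, across which $\tau$ jumps.

\begin{theorem}[Brownian spacetime as a scaling limit]\label{thm:main}
For every $H\geq1/2$ there are constants $c=c(H)\in[1/2,\infty)$ and $\lambda=\lambda(H)\in[H/2,H]$ with the following property. Under \eqref{eq:profile}, the triangulations $\cT_r$ can be coupled with $\M_c(L)$ so that almost surely:
\begin{enumerate}
\item[(i)] $\vol_r\to\vol$ in total variation on compact sets;
\item[(ii)] the sets $\{(x,y):x\preceq_r y\}$ converge to the closure of $\{(x,y):x\ll y\}$ in the sense of Kuratowski;
\item[(iii)] on every compact set of pairs disjoint from $\cN$, the relations $\preceq_r$ and $\ll$ coincide for large $r$, and
\[
r^{-1}\tau_r\longrightarrow\lambda\,\tau\qquad\text{uniformly.}
\]
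\end{enumerate}
The set $\cN$ has measure zero. Moreover $c(1/2)=1/2$, and $c(H)\to\infty$ as $H\to\infty$.
\end{theorem}

The usual CDT ensembles on the sphere, cylinder or plane are uniform given the lengths of their slices, so the theorem applies to them conditionally on these lengths. We spell out the basic case. Close the first and last slices by fans of triangles around two poles, and let $\cT^{(n)}$ be uniform among the resulting rooted triangulations of the sphere with $2n$ triangles. Let $\be$ be a normalized Brownian excursion. We write $\M_c$ for $\M_c(L)$ when $L$ is the occupation density of $\sqrt2\,\be$ and $I=(0,\sqrt2\max\be)$.

\begin{corollary}\label{cor:sphere}
Let $x_1^n,\dots,x_k^n$ be independent uniform points of $\cT^{(n)}$, and let $x_1,\dots,x_k$ be independent points of $\M_{c(H)}$ with law $\vol$. Then
\[
\big(n^{-1/2}\,\tau_{\cT^{(n)}}(x_i^n,x_j^n)\big)_{i,j\leq k}
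\xrightarrow[n\to\infty]{(d)}
\big(\lambda(H)\,\tau(x_i,x_j)\big)_{i,j\leq k}.
\]
\end{corollary}

This statement does not involve any drawing. Convergence of these matrices is the intrinsic form of measured Lorentzian Gromov--Hausdorff convergence proposed, for continuous time separations, by Braun and S\"amann \cite{BS}. In Section \ref{sec:cones} we also obtain convergence of finite nets of causal diamonds, in the spirit of Mondino and S\"amann \cite{MS}.

\subsection{The Brownian spacetime as two flows of light rays}\label{sec:def}

Let $(B_k,B_k')_{k\geq1}$ be independent two-sided Brownian motions and put
\[
F(dt,\theta)=\sum_{k\geq1}\frac{\cos(2\pi k\theta)\,dB_k(t)+\sin(2\pi k\theta)\,dB_k'(t)}{\pi k}.
\]
This field is white in time. Its spatial covariance is the $1$-periodic function given by $b(g)=\frac16-g(1-g)$ on $[0,1]$. For $x\in I\times\R$, let $X_x^\pm$ be the solutions of
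\begin{equation}\label{eq:sde}
dX(t)=\pm\frac{c}{L(t)}\,dt+\frac1{\sqrt{L(t)}}\,F(dt,X(t)),\qquad t\geq t_x,\quad X(t_x)=\theta_x.
\end{equation}
Let $Q$ be the set of rational points of $I\times\R$. For $q\in Q$ we call $X_q^+$ a \emph{right ray} and $X_q^-$ a \emph{left ray}. A ray $X$ \emph{passes left} of $x$ if it starts strictly before $t_x$ and $X(t_x)<\theta_x$. Passing right is defined in the same way.

We set $x\ll y$ if $t_x<t_y$ and both of the following hold:
\begin{itemize}
\item some right ray passes left of $x$ and right of $y$;
\item some left ray passes right of $x$ and left of $y$.
\end{itemize}
Two points of $I\times\T$ are related if they have related lifts. This defines the \emph{Brownian spacetime} $\M_c(L)$. The relation $\ll$ is open, and it is transitive because rays of the same type do not cross (Lemma \ref{lem:sde}). The next theorem says that nothing collapses.

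\begin{theorem}[The order determines the topology]\label{thm:top}
Let $c=c(H)$. Almost surely, the diamonds $\{w:y\ll w\ll z\}$ of $\M_c(L)$ form a basis of the usual topology of $I\times\T$. In particular $\M_c$, with the topology defined by its order, is a sphere with its two poles removed.
\end{theorem}

The space $\M_{1/2}$ is also the missing case $\alpha=2$ of the model of \cite{BCS}. Let $\mu$ be a law on $\{-1,0,1,\dots\}$ and let $\mathcal G_n^\mu$ be the random causal map of that paper, whose definition is recalled in Section \ref{sec:univ}. Let $h$ be the graph distance to its bottom vertex. Write $u\preceq v$ if the graph distance between $u$ and $v$ equals $h(v)-h(u)$.

\begin{theorem}[Universality]\label{thm:univ}
Suppose that $\mu$ is centered with variance $\sigma^2\in(0,\infty)$. Let $v_1,\dots,v_k$ be independent uniform vertices of $\mathcal G_n^\mu$, and let $x_1,\dots,x_k$ be independent points of $\M_{1/2}$ with law $\vol$. As $n\to\infty$ along the values for which the model is defined,
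\[
\Big((\one_{v_i\preceq v_j})_{i\neq j},\ \big(\tfrac{\sqrt2}{\sigma\sqrt n}h(v_i)\big)_i\Big)
\xrightarrow{(d)}\Big((\one_{x_i\ll x_j})_{i\neq j},\ (t_{x_i})_i\Big).
\]
Moreover $\P(v_1\preceq v_2\text{ or }v_2\preceq v_1)\to1/2$.
\end{theorem}

The most surprising part of Theorem \ref{thm:main} is the formula \eqref{eq:tau}. In Minkowski space, a traveller moving at nearly the speed of light hardly ages. In a large causal triangulation such a traveller can age at nearly the maximal rate, so there is no twin paradox in the limit. In particular the slices can be recovered from $\tau$, and Lorentz invariance is not restored at large scales. This is a geometric counterpart of the identification of the CDT Hamiltonian with that of Ho\v{r}ava--Lifshitz gravity \cite{AGSW}.

The reason for \eqref{eq:tau} is that the gap between two parallel curves is a critical branching process, whose fluctuations over $m$ slices have order $m$. We reward a curve both for its proper time and for ending far to the right. By superadditivity, optimizing over two consecutive blocks separately is nearly as good as optimizing over their union. This would fail if the first optimizer ended far from the light ray, because the remaining gap could become very large in the second block. The argument is given in Proposition \ref{prop:key}. It is related in spirit to the subadditive argument of \cite{CHN} and to the rounding argument of Aizenman and Wehr \cite{AW}.

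Several of our continuum ingredients have appeared before. For $c=0$ and constant $L$, equation \eqref{eq:sde} gives the Brownian flow on the circle that Bertoin and Le Gall \cite{BLG} associated with Kingman's coalescent. Squared Bessel and Jacobi flows with several drifts are studied in \cite{AHS,AWY}, and \cite{AWY} relates them to the skew Brownian flow of \cite{BK}. That flow appears in our proof of Theorem \ref{thm:univ}. The idea of reading an order from the signs of solutions driven by one excursion is taken from the work of Borga and Maazoun \cite{BM} and Borga \cite{Bo} on permutons.

Our method gives neither a formula for $\lambda$ nor a rate of convergence.

\begin{question}
For $x\ll y$, what is the order of the fluctuations of $\tau_r(x,y)$, and do they have a scaling limit?
\end{question}

\section{Discrete encodings and light rays}\label{sec:rays}

In this section we show that the extremal causal curves of $\cT_r$ converge to the solutions of \eqref{eq:sde}. Unless stated otherwise we work on the universal cover, where $\theta$ is real and the slices are lines. For a vertex $v$, we write $v+k$ for the vertex $k$ edges to its right. All estimates are uniform over the slices whose times lie in a fixed compact subinterval of $I$. Constants may depend on that interval, on $L$ and on $H$.

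\subsection{Coding by compositions}

Let $\xi_v$ be the number of down triangles with apex $v$. Let $P^-(v)$ and $P^+(v)$ be the leftmost and rightmost neighbours of $v$ in the next slice, and write $P_i^\pm$ for the iterates of these maps. Thus $P^+(v)=P^-(v)+\xi_v$, and $P^+(v)=P^-(v+1)$ is the apex of the up triangle with base $[v,v+1]$.

Let $\cF_j$ be generated by the drawing of $\cT_r$ up to slice $j$. The next strip is determined by the numbers $\xi_v$ on slice $j$. Given $\cF_j$, they form a uniform composition of $\ell_{j+1}$ into $\ell_j$ non-negative parts. By \eqref{eq:profile} we have $\ell_{j+1}/\ell_j\to1$. Hence the $\xi_v$ have uniformly exponential tails, and any fixed number of them converge to independent variables with
\begin{equation}\label{eq:geom}
\P(\xi=k)=2^{-k-1},\qquad k\geq0.
\end{equation}
This law has mean $1$ and variance $2$.

Once the root is forgotten, the model is invariant under $\theta\mapsto-\theta$, and $t\mapsto-t$ turns it into the model with reversed lengths. Indeed, marking a vertex of the last slice only multiplies all counts by a constant, so it suffices to check that \eqref{eq:gauge} is symmetric in time. List the non-horizontal edges of a strip from left to right, and let $d_i$ be their angular displacements. Across an up triangle with base $e$ we have $d_{i+1}^2-d_i^2=-2\Delta_e/\ell_j$. Across a down triangle with base $e'$ this difference is $-2\Delta_{e'}'/\ell_{j+1}$, where $\Delta'$ is the time-reversed version of $\Delta$. Summing over one period shows that $\sum\Delta_e=0$ if and only if $\sum\Delta_{e'}'=0$.

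\begin{lemma}\label{lem:delta}
Let $e,e'$ be edges of slice $j$ whose midpoints are at angular distance $g$. Then
\[
\E[\Delta_e\mid\cF_j]=0,\qquad
\E[\Delta_e\Delta_{e'}\mid\cF_j]=\frac{b(g)+o(1)}{\ell_j},\qquad
\E[\Delta_e^6\mid\cF_j]=O(r^{-3}).
\]
\end{lemma}

\begin{proof}
Condition on $\cF_j$ and write $\ell=\ell_j$, $\ell'=\ell_{j+1}$. Suppose that $e'$ is $k$ edges to the right of $e$, where $0<k<\ell$ and $g=k/\ell$. Then $\Delta_{e'}-\Delta_e=\Sigma/\ell'-g$, where $\Sigma$ is the sum of $k$ parts of the composition. The variable $\Sigma$ is binomial with $\ell'$ trials and a $\mathrm{Beta}(k,\ell-k)$ success probability. So $\Delta_{e'}-\Delta_e$ is centered, its sixth moment is $O(r^{-3})$, and
\[
\E(\Delta_{e'}-\Delta_e)^2=g(1-g)\frac{\ell+\ell'}{\ell'(\ell+1)}=\frac{2g(1-g)+o(1)}{\ell}.
\]
By \eqref{eq:gauge} we have $\Delta_e=\ell^{-1}\sum_{e'}(\Delta_e-\Delta_{e'})$, which gives the first and third claims. By \eqref{eq:gauge} and cyclic symmetry,
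\[
\E\Delta_e^2=\frac1{2\ell}\sum_{e'}\E(\Delta_{e'}-\Delta_e)^2=\frac{1/6+o(1)}{\ell}.
\]
The second claim follows by polarization.
\end{proof}

\subsection{Light rays}

The \emph{right ray} $R_x^+$ from a point $x$ of $\cT_r$ is the causal curve that always moves in the direction $dz=H\,dh$, within the rightmost triangle available to it. The left ray $R_x^-$ is its mirror image. We view rays as functions from times to angles.

Explicitly, put $\omega=(2H-1)/(2H+1)\in[0,1)$. A right ray leaving the base of an up triangle at distance $a\in[0,1)$ from its left end reaches the right side at height $(1-\omega)(1-a)$. If it enters an up triangle from the left at height $u$, it leaves at height $1-\omega(1-u)$. If it enters a down triangle at height $u<\omega$, it leaves at height $u/\omega$. If $u\geq\omega$, it reaches the base of that triangle.

\begin{lemma}\label{lem:rays}
The following statements and their mirror images hold.
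\begin{enumerate}
\item[(a)] A causal curve that is weakly to the left of a right ray at some time remains so afterwards.
\item[(b)] We have $x\preceq y$ if and only if $t_x\leq t_y$ and $R_x^-(t_y)\leq\theta_y\leq R_x^+(t_y)$.
\item[(c)] There is an integer $K=K(H)$, with $K(1/2)=0$, such that the right ray from a vertex $v$ meets the next slice in $[P^+(v),P^+(v)+K]$.
\item[(d)] The largest angular displacement of a causal curve within one strip tends to zero in probability.
\end{enumerate}
\end{lemma}

\begin{proof}
At each of its points, a right ray takes the rightmost causal direction. This gives (a) and the direct implication in (b). Conversely, a past-directed causal curve from a point between the two rays must hit one of them, and we concatenate the two curves.

For (c), if $H=1/2$ the ray follows the edge from $v$ to $P^+(v)$. Otherwise it leaves the up triangle with apex $P^+(v)$ at height $1-\omega$. Each down triangle that it crosses divides its height by $\omega$, so it crosses a bounded number of them.

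By (a) and (c), a causal curve leaving the edge $[v,v+1]$ of slice $j$ stays between two edges of the strip that end at $P^-(v)-K$ and $P^+(v+1)+K$. These ends are $\xi_v+\xi_{v+1}+2K$ edges apart. Every edge crossing the strip has angular extent at most $\max_e|\Delta_e|+1/\ell_j$. Now (d) follows from the sixth moment bound, the exponential tails of the $\xi_v$, and a union bound over $O(r^2)$ edges and vertices.
\end{proof}

\subsection{The half-plane model and the speed of light}

The \emph{half-plane model} $\cH$ has slices indexed by $0,1,2,\dots$, each a copy of $\Z$, and independent variables $\xi_v$ with law \eqref{eq:geom}. Let $o$ be a vertex of slice $0$. We identify a point of slice $m$ with its signed distance along the slice from $P_m^+(o)$. Since $\E\xi=1$, we have $\E P_m^+(v)=v$ for every vertex $v$ of slice $0$.

Suppose that a vertex $v$ of slice $m$ is chosen using only the first $m$ strips. Then the part of $\cH$ above slice $m$, rooted at $v$, is an independent copy of $\cH$. A point with coordinate $Y'$ in slice $m'$ of this copy has coordinate $Y''=P_{m'}^+(v)+Y'$ in $\cH$. For integrable $v$ and $Y'$ we get
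\begin{equation}\label{eq:add}
\E Y''=\E v+\E Y'.
\end{equation}

Let $\rho_m$ be the position in slice $m$ of the right ray from $o$. By Lemma \ref{lem:rays}(c) we have $\rho_m\geq0$ and $\E\rho_m\leq Km$. After slice $m$ this ray lies between those from $\lfloor\rho_m\rfloor$ and $\lceil\rho_m\rceil$, so \eqref{eq:add} gives $|\E\rho_{m+m'}-\E\rho_m-\E\rho_{m'}|\leq1$. Hence there is a constant $c=c(H)\in[\frac12,\frac12+K]$ such that
\begin{equation}\label{eq:c}
|\E\rho_m-(c-\tfrac12)m|\leq1\qquad\text{for all }m.
\end{equation}
In particular $c(1/2)=1/2$. As $H\to\infty$ we have $\omega\to1$, so $\rho_1\to\infty$ almost surely and $c(H)\to\infty$. From now on $c=c(H)$.

Given an interval $[v_0,w_0]$ of slice $0$ with integer ends, put $v_{i+1}=P^-(v_i)-K$ and $w_{i+1}=P^+(w_i)+K$. The causal future of the interval meets slice $i$ inside $[v_i,w_i]$. Let $W_i=w_i-v_i$. Then $W_{i+1}$ is $2K$ plus the sum of $W_i+1$ new variables $\xi$, so in $\cH$
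\begin{equation}\label{eq:width}
\E W_m=W_0+(2K+1)m,\qquad\|W_m\|_2\leq C(W_0+m).
\end{equation}

Fix $m$ and take $[v_0,w_0]=[-2m,0]$. We call a quantity $f$ \emph{local} if $|f|\leq C(1+W_m)$ and $f$ is determined by $W_m$ and by the triangles of the first $m$ strips that meet the causal future of $[-2m,0]$. For a vertex $v$ of $\cT_r$, let $f(v)$ be the same quantity computed in the cover of $\cT_r$, with $v$ in the role of $o$.

\begin{lemma}\label{lem:local}
Let $f$ be local and let $v$ be an $\cF_j$-measurable vertex of slice $j$. Then $\E[f(v)\mid\cF_j]\to\E_\cH f$, uniformly in $j$ and $v$. If $Y$ is a local choice of a point of slice $m$, then
\begin{equation}\label{eq:drift}
\E[\theta_{Y(v)}-\theta_v\mid\cF_j]=\frac{\E_\cH Y+m/2+o(1)}{\ell_j}.
\end{equation}
\end{lemma}

\begin{proof}
Index the vertices of slice $j+i$ from $P_i^+(v)$. Given $\cF_j$, the resulting array of variables $\xi$ converges in law to that of $\cH$ in the product topology. In $\cH$, the value of $f$ is almost surely determined by finitely many entries. Hence $f(v)$ converges in law. In $\cT_r$, Minkowski's inequality gives $\|W_{i+1}\|_2\leq C(\|W_i\|_2+1)$, so $f(v)$ is bounded in $L^2$ and its mean converges.

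For \eqref{eq:drift}, Lemma \ref{lem:delta} shows that a step $P^+$ from slice $j+i$ has mean angular displacement $1/(2\ell_{j+i})$. The angle from $P_m^+(v)$ to $Y(v)$ is the coordinate of $Y(v)$ divided by $\ell_{j+m}$.
\end{proof}

\subsection{Scaling limit of the rays}

We first check that \eqref{eq:sde} is well posed. It is convenient to use the clock $d\eta=dt/L(t)$. In this clock each solution is a Brownian motion with variance $1/6$ and drift $\pm c$. The difference $G$ of two solutions satisfies
\begin{equation}\label{eq:gap}
d\langle G\rangle=2\{G\}(1-\{G\})\,d\eta\leq2|G|\,d\eta,
\end{equation}
where $\{G\}$ is the fractional part of $G$. In particular $G$ has no local time at zero \cite[Section IX.3]{RY}.

\begin{lemma}\label{lem:sde}
Equation \eqref{eq:sde} has a unique strong solution from each point. Two solutions with the same sign stay together once they meet. If they are at distance $g$ at time $s$, the conditional probability that they have not met by time $s'>s$ is at most $C(s,s')g$.
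\end{lemma}

\begin{proof}
For solutions with the same sign, Tanaka's formula shows that $|G|$ is a non-negative martingale, so it is absorbed at zero. This proves pathwise uniqueness and coalescence. Weak solutions exist since the coefficients are bounded and continuous on compact time intervals. The Yamada--Watanabe theorem \cite{Ku} then gives strong solutions.

For $0<g<1$, the process $G$ is a Wright--Fisher diffusion. By its classical duality with Kingman's coalescent, $\P(G_\eta=0)=\E(1-g)^{N_\eta}\geq1-g\,\E N_\eta$. Here $N_\eta$ is the number of blocks of the coalescent started from infinity, which has finite mean.
\end{proof}

For $q\in Q$, let $q_r$ be a vertex of slice $\lceil rt_q\rceil$ closest to the angle $\theta_q$. We extend all rays as constants before their starting times.

\begin{proposition}\label{prop:rays}
The rays $(R_{q_r}^\pm)_{q\in Q}$ converge jointly in law to $(X_q^\pm)_{q\in Q}$, each for the locally uniform topology.
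\end{proposition}

\begin{proof}
Let $\theta_j$ be the angle of a right ray in slice $j$, and let $e_j=[v,v+1)$ be the edge containing it. Write
\[
\theta_{j+1}-\theta_j=\Delta_{e_j}+\zeta_j.
\]
By Lemma \ref{lem:rays}(c) we have $|\zeta_j|\leq C(1+\xi_{v+1})/r$.

Fix $m$. We bound the ray by those from $v$ and $v+1$, and apply \eqref{eq:drift} with $Y=\rho_m$. Together with \eqref{eq:c} and the centering of the $\Delta_{e_i}$, this gives for large $r$
\begin{equation}\label{eq:block}
\E\Big[\sum_{i=j}^{j+m-1}\zeta_i\,\Big|\,\cF_j\Big]=\E[\theta_{j+m}-\theta_j\mid\cF_j]\in\Big[\frac{cm-3}{\ell_j},\frac{cm+3}{\ell_j}\Big].
\end{equation}
Group the $\zeta_i$ in blocks of length $m$. The centered block sums are $O(r/m)$ martingale increments of $L^2$ norm $O(m/r)$, so their partial sums tend to zero uniformly in probability. An incomplete block contributes at most $m\max|\zeta_i|$, which also tends to zero. Letting $r\to\infty$ and then $m\to\infty$, we see that the partial sums of the $\zeta_i$ converge locally uniformly in probability to $c\int dt/L$. For left rays the limit is $-c\int dt/L$.

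By Lemma \ref{lem:delta} and Burkholder's inequality, the martingales $\sum\Delta_{e_j}$ are bounded in $L^6$ and satisfy Kolmogorov's tightness criterion. By Lemma \ref{lem:rays}(d), the rays are therefore tight. Lemma \ref{lem:delta} also identifies the brackets. In any subsequential limit $(X_1,\dots,X_k)$ of finitely many rays, each $X_i$ has drift $\pm c\,dt/L$ after its starting time, and $d\langle X_i,X_{i'}\rangle=b(X_i-X_{i'})\,dt/L$ once both have started. By martingale representation, the $X_i$ solve \eqref{eq:sde} with a common field $F$ on an extension of the probability space. Lemma \ref{lem:sde} determines their joint law.
\end{proof}

\section{The Brownian spacetime and its order}\label{sec:order}

We now prove Theorem \ref{thm:top} and the convergence of the order. Say that a pair $(x,y)$ in $I\times\R$ is \emph{separated} if one of the following holds:
\begin{itemize}
\item $t_y<t_x$;
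\item some right ray passes right of $x$ and left of $y$;
\item some left ray passes left of $x$ and right of $y$.
\end{itemize}
This is an open condition. It excludes $x\ll y$, since rays of the same type do not cross.

\subsection{The light cone of a fixed point}

\begin{lemma}\label{lem:flow}
Almost surely, the following statements and their mirror images hold.
\begin{enumerate}
\item[(a)] At every time, the positions of the right rays started earlier are dense. On compact time intervals the right rays are equicontinuous.
\item[(b)] For all $s<s'$, the right rays started before $s$ occupy a locally finite set at time $s'$.
\item[(c)] A right ray and a left ray never coincide on a time interval.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eps=2^{-k}$ and consider the rays from the grid $\eps^3\Z\times\eps\Z$ in a compact time interval. There are $O(\eps^{-4})$ of them up to integer translation. By a Gaussian tail bound and the Borel--Cantelli lemma, for large $k$ none of them moves by more than $\eps$ within time $2\eps^3$ of its start. All other right rays are trapped between these, which gives (a).

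It suffices to prove (b) for rational $s,s'$. Take finitely many rays and their integer translates. At time $s$ their successive gaps over one period add up to $1$. By Lemma \ref{lem:sde}, the expected number of their positions modulo $1$ at time $s'$ is at most $C(s,s')$. We conclude by monotone convergence.

Finally, the difference of a right ray and a left ray is a continuous semimartingale with drift $2c\,d\eta$, so it is not constant on any interval.
\end{proof}

\begin{lemma}\label{lem:cone}
Fix $x\in I\times\R$. Almost surely $X_x^-(t)<X_x^+(t)$ for all $t>t_x$, and
\[
\{y:x\ll y\}=\{y:t_y>t_x,\ X_x^-(t_y)<\theta_y<X_x^+(t_y)\}.
\]
Moreover $(x,y)$ is separated for every $y$ outside the closure of this set.
\end{lemma}

\begin{proof}
Let $G=X_x^+-X_x^-$. By \eqref{eq:gap} and Tanaka's formula, its negative part is a supermartingale started from zero, so $G\geq0$. As in Lemma \ref{lem:flow}(c), it takes positive values arbitrarily soon after $t_x$. While $0<G<1$, It\^o's formula shows that $\log G$ has drift $(2c-1+G)G^{-1}d\eta$, which is non-negative because $c\geq1/2$. A local submartingale that is bounded above cannot tend to $-\infty$. So $G$ never returns to zero.

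By Lemma \ref{lem:flow}(a), right rays pass arbitrarily close to $x$ on both sides. By Lemma \ref{lem:sde}, for every $t>t_x$ there is almost surely one on each side that has merged with $X_x^+$ by time $t$. The same holds for left rays, and the remaining claims follow.
\end{proof}

\begin{lemma}\label{lem:reverse}
Reversing time and the order in $\M_c(L)$ gives a space with the law of $\M_c(L(-\,\cdot))$. The same holds on the cover.
\end{lemma}

\begin{proof}
Proposition \ref{prop:rays} also applies to the rays of the time-reversed triangulations, which we call backward rays. Along a subsequence, realize the convergence of the forward and backward rays almost surely on one probability space.

Suppose that $x\ll y$, and let $X$ be a forward right ray passing left of $x$ and right of $y$. By Lemma \ref{lem:flow}(a), some backward left ray $\hat X$ passes strictly between $y$ and $X$ at time $t_y$. The discrete approximation of $X$ is a causal curve of the reversed triangulation. By Lemma \ref{lem:rays}(a), for large $r$ it stays weakly to the right of the approximation of $\hat X$ at earlier times. Hence $\hat X$ passes right of $y$ and left of $x$. Together with the mirror statement, this shows that $y$ precedes $x$ in the order defined by the backward rays. The converse is symmetric.
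\end{proof}

\subsection{Topology}

Lemma \ref{lem:cone} concerns a fixed point. For the topology we must also exclude exceptional points whose cones are closed up.

\begin{proof}[Proof of Theorem \ref{thm:top}]
We claim that almost surely, for every $x\in I\times\R$ and every $t_1>t_x$ in $I$, there is $z$ with $x\ll z$ and $t_z\leq t_1$.

Choose $s\in(t_x,t_1)$ and consider the right rays passing left of $x$. Their positions at time $s$ form a non-empty set that is bounded above and, by Lemma \ref{lem:flow}(b), locally finite. So one of them, say $X^+$, is rightmost at time $s$ and hence at all later times. Similarly, among the left rays passing right of $x$, let $X^-$ be leftmost from time $s$ on.

Suppose that $X^+<X^-$ somewhere in $(s,t_1)$. Then there is $q\in Q$ with $t_q>s$ and $X^+(t_q)<\theta_q<X^-(t_q)$. By Lemmas \ref{lem:cone} and \ref{lem:reverse}, almost surely the past of every rational point contains points at all earlier times. So there is $x'\ll q$ with $t_{x'}=t_x$. If $\theta_{x'}\leq\theta_x$, the right ray witnessing $x'\ll q$ passes left of $x$ and right of $q$, contrary to the choice of $X^+$. If $\theta_{x'}>\theta_x$, the left ray contradicts the choice of $X^-$. Thus $X^-\leq X^+$ on $(s,t_1)$. By Lemma \ref{lem:flow}(c) there is a point $z$ strictly between them, and $x\ll z$. This proves the claim.

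By Lemma \ref{lem:reverse} the claim also holds towards the past. Every point therefore lies in open diamonds of arbitrarily small height. If $y\ll w$, then $|\theta_w-\theta_y|$ is at most the largest oscillation of a ray on $[t_y,t_w]$. By equicontinuity, diamonds of small height have small diameter, both on the cover and on the cylinder.
\end{proof}

\begin{lemma}\label{lem:closure}
Almost surely, every pair that is not separated lies in the closure of $\ll$. The set $\cN$ has measure zero.
\end{lemma}

\begin{proof}
Suppose that $(x,y)$ is not separated. By the preceding proof, we can choose $x'\ll x$ and $y\ll y'$ arbitrarily close to $x$ and $y$. A right ray passing left of $x'$ and right of $x$ cannot pass left of $y$. At time $t_y$ it is therefore to the right of the right ray witnessing $y\ll y'$, so it passes right of $y'$. With the mirror statement, this gives $x'\ll y'$.

On the cover, the boundary of $\ll$ has measure zero by Lemma \ref{lem:cone} and Fubini's theorem. By equicontinuity, related points in a compact time interval are at bounded angular distance. Hence $\cN$ is contained in the projection of that boundary.
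\end{proof}

\subsection{Convergence of the order}

\begin{proposition}\label{prop:order}
Suppose that the convergence in Proposition \ref{prop:rays} is almost sure. Then almost surely the following holds on the cover and on the cylinder, whenever $x_r\to x$ and $y_r\to y$. If $x\ll y$, then $x_r\preceq_r y_r$ for large $r$. If $(x,y)$ is outside the closure of $\ll$, then $x_r\not\preceq_r y_r$ for large $r$.
\end{proposition}

\begin{proof}
Consider first the cover. If $x\ll y$, then for large $r$ a discrete right ray passes left of $x_r$ and right of $y_r$. Hence $R_{x_r}^+$ passes right of $y_r$. Similarly $R_{x_r}^-$ passes left of $y_r$, and Lemma \ref{lem:rays}(b) applies. If $(x,y)$ is outside the closure, it is separated by Lemma \ref{lem:closure}. Then either $t_y<t_x$, or for large $r$ the approximation of the separating ray blocks all causal curves from $x_r$ to $y_r$, by Lemma \ref{lem:rays}(a).

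On the cylinder, the first statement follows by lifting. For the second, suppose that $x_r\preceq_r y_r$ along a subsequence, and choose related lifts with the first one converging. The second is trapped between two converging rays, so it converges along a further subsequence. The limiting pair lies in the closure of $\ll$ by the result on the cover.
\end{proof}

\section{Proper time and the absence of time dilation}\label{sec:time}

The convergence of the time separation rests on two estimates. The constant $\lambda$ is defined in \eqref{eq:lambda} below.

\begin{proposition}[Upper bound]\label{prop:upper}
For every compact interval $J\subset I$,
\[
\sup\big\{r^{-1}\tau_r(x,y)-\lambda(t_y-t_x):\ x\preceq_r y,\ t_x,t_y\in J\big\}\longrightarrow0\quad\text{in probability.}
\]
\end{proposition}

\begin{proposition}[Curves following the light rays]\label{prop:fast}
Let $q\in Q$ and let $t_1>t_q$ belong to $I$. There are causal curves $\Gamma_r^\pm$ from $q_r$ to time $t_1$, and random errors $\delta_r\to0$ in probability, with two properties. First, $|\Gamma_r^\pm-R_{q_r}^\pm|\leq\delta_r$. Second, the proper time of $\Gamma_r^\pm$ between any two times $s<t$ is at least $r(\lambda(t-s)-\delta_r)$.
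\end{proposition}

We first deduce our main results from these estimates.

\begin{proof}[Proof of Theorem \ref{thm:main}]
In the strip above slice $j$, the density of $\vol_r$ is $\ell_j/r$ on up triangles and $\ell_{j+1}/r$ on down triangles. This gives (i).

By Skorokhod's theorem, we may assume that the rays converge almost surely, and that the errors in Propositions \ref{prop:upper} and \ref{prop:fast} tend to zero almost surely for all rational choices of the parameters. We include the errors in Proposition \ref{prop:fast} for the time-reversed triangulations. Proposition \ref{prop:order} then gives (ii) and the statement about the order in (iii). In view of Proposition \ref{prop:upper}, it remains to prove that
\begin{equation}\label{eq:liminf}
\liminf r^{-1}\tau_r(x_r,y_r)\geq\lambda(t_y-t_x)\qquad\text{if }x_r\to x,\ y_r\to y,\ x\ll y.
\end{equation}

Work on the cover. Since $\ll$ is open, the proof of Theorem \ref{thm:top} provides $q,q'\in Q$ arbitrarily close to $x,y$ with $x\ll q\ll q'\ll y$. Run the curves $\Gamma_r^\pm$ from $q_r$ until after time $t_{q'}$. Let $\hat\Gamma_r$ be a past-directed curve given by Proposition \ref{prop:fast}, started from a vertex $q_r'\to q'$ and run until before time $t_q$.

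By Lemma \ref{lem:cone}, for large $r$ the vertex $q_r'$ lies strictly between $\Gamma_r^-$ and $\Gamma_r^+$. These two curves start from the same point, so $\hat\Gamma_r$ meets one of them. Concatenating at the meeting point gives a causal curve from $q_r$ to $q_r'$ with proper time at least $r(\lambda(t_{q'}-t_q)-o(1))$. By Proposition \ref{prop:order}, we have $x_r\preceq_r q_r$ and $q_r'\preceq_r y_r$ for large $r$. Letting $q\to x$ and $q'\to y$ proves \eqref{eq:liminf}. The claims about $\cN$ and $c$ were proved in Lemma \ref{lem:closure} and after \eqref{eq:c}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
Reading the $\xi_v$ as numbers of children turns $\cT^{(n)}$ into a uniform plane tree with $n$ edges, whose generation sizes are the $\ell_j$. Take $r=\sqrt n$. By the theorem of Drmota and Gittenberger \cite{DrG}, the function $r^{-1}\ell_{\lfloor rt\rfloor}$ converges in law, for the locally uniform topology, to the occupation density $L$ of $\sqrt2\,\be$. This density is continuous, and positive on $I=(0,\sqrt2\max\be)$.

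Make this convergence almost sure and apply Theorem \ref{thm:main} conditionally on the lengths. All the measures have mass one, so by (i) the sampled points can be coupled to agree with probability tending to one. Pairs of distinct sampled points almost surely avoid $\cN$, and (iii) concludes the proof.
\end{proof}

\subsection{Ageing at the speed of light}

In this subsection we work in $\cH$, with time separation $\tau_\cH$. For $p\geq0$ put
\[
T_m^p=\max\{\tau_\cH(o,y)+py:\ y\text{ a vertex of slice }m,\ o\preceq y\}.
\]
The choice $y=0$ is allowed, so $0\leq\E T_m^p\leq(H+pK)m$. Follow a maximizer to slice $m$, and then a maximizer in the copy of $\cH$ rooted there. By \eqref{eq:add} this gives $\E T_{m+m'}^p\geq\E T_m^p+\E T_{m'}^p$. Hence $\E T_m^p/m$ has a finite limit for each $p$. We define
\begin{equation}\label{eq:lambda}
\lambda=\lim_{m\to\infty}\frac{\E T_m^0}m=\sup_m\frac{\E T_m^0}m\leq H.
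\end{equation}
If $\xi_o\geq1$, the axis of a down triangle with apex $o$, followed by that of the up triangle above it, has proper time $2H$. So $\E T_2^0\geq H$ and $\lambda\geq H/2$.

Concatenating many maximizers of a fixed depth and using the law of large numbers shows that $\liminf T_m^0/m\geq\lambda$ almost surely. These variables are bounded and have mean at most $\lambda$. Therefore
\begin{equation}\label{eq:lln}
T_m^0/m\longrightarrow\lambda\quad\text{in probability.}
\end{equation}

The next proposition is the heart of the paper. It says that the maximal speed and the maximal rate of ageing can be approached simultaneously.

\begin{proposition}\label{prop:key}
Let $\eps>0$. For all large $m$ there is a local choice of a vertex $Y$ of slice $m$, with $o\preceq Y$, such that
\[
\E Y\geq(c-\tfrac12-\eps)m\qquad\text{and}\qquad\E\,\tau_\cH(o,Y)\geq(\lambda-\eps)m.
\]
\end{proposition}

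\begin{proof}
Take $p=\eps/(4K+2)$ and let $Y$ be the rightmost maximizer in $T_m^p$. Compare it with a maximizer in $T_m^0$. The two are at distance at most $W_m$, computed from $W_0=0$. By \eqref{eq:width},
\[
\E\,\tau_\cH(o,Y)\geq\E T_m^0-p(2K+1)m=\E T_m^0-\eps m/2.
\]
This proves the second claim.

Let $w=\lfloor\rho_m\rfloor$ be the rightmost vertex of slice $m$ in the future of $o$. The optimality of $Y$ gives $0\leq w-Y\leq Hm/p$. By \eqref{eq:c}, it is thus enough to prove that $(w-Y)/m\to0$ in probability.

Let $Y''$ be the vertex of slice $2m$ chosen by the same rule in the copy of $\cH$ rooted at $Y$. Consider the loss caused by optimizing the two halves separately,
\[
D=T_{2m}^p-\big(\tau_\cH(o,Y)+\tau_\cH(Y,Y'')+pY''\big).
\]
It is non-negative, and by \eqref{eq:add}
\begin{equation}\label{eq:loss}
\E D=\E T_{2m}^p-2\,\E T_m^p=o(m).
\end{equation}

Put $z_0=Y$ and $z_{i+1}=P^+(z_i)+K$, so that $Y''\leq z_m$ by Lemma \ref{lem:rays}. Let $G_i=P_i^+(w)-z_i$. The vertex $P_m^+(w)$ is a competitor in $T_{2m}^p$, and hence
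\begin{equation}\label{eq:loss2}
D\geq p\,G_m-2Hm.
\end{equation}
Condition on the first $m$ strips. We have $G_0=w-Y$. As long as $G_i>0$, the variable $G_{i+1}$ is the sum of $G_i$ new copies of $\xi$, minus $K$.

Fix $\delta>0$. Started from $\lceil\delta m\rceil$, this chain has the diffusion limit $dG=-K\,dt+\sqrt{2G}\,dB$ when time and space are divided by $m$, up to its exit from any compact subinterval of $(0,\infty)$. The diffusion is non-degenerate on $(0,\infty)$. With positive probability it stays positive until time $1$ and ends above $(2H+1)/p$. The chain is also stochastically increasing in its starting point. By \eqref{eq:loss2}, there is thus $\kappa=\kappa(\delta,p,H)>0$ such that for large $m$
\[
\P(D\geq m)\geq\kappa\,\P(w-Y\geq\delta m).
\]
The left side tends to zero by \eqref{eq:loss} and Markov's inequality, which completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fast}]
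By symmetry it suffices to construct $\Gamma_r^+$. Fix $\eps>0$, and take $m\geq4/\eps$ and $Y$ as in Proposition \ref{prop:key}. In the cover of $\cT_r$, put $v_0=q_r$ and $v_{k+1}=Y(v_k)$, and let $j_k$ be the slice of $v_k$. Join $v_k$ to $v_{k+1}$ by a causal curve whose proper time is within $1$ of the supremum, and call the concatenation $\Gamma$.

The proper times of the pieces are at most $Hm$. By Lemma \ref{lem:local}, their conditional means are at least $(\lambda-2\eps)m$ for large $r$. Doob's inequality shows that, with probability tending to one, the proper time of $\Gamma$ on every interval $[s,t]$ up to time $t_1$ is at least $r(\lambda(t-s)-C\eps)$.

Let $g_k$ be the angle from $v_k$ to the ray $R_{q_r}^+$ in slice $j_k$. Then $g_0=0$, and $g_k\geq0$ because $\Gamma$ is causal. By \eqref{eq:drift} and \eqref{eq:block}, for large $r$,
\[
\E[g_{k+1}-g_k\mid\cF_{j_k}]\leq\frac{\eps m+4}{\ell_{j_k}}\leq\frac{2\eps m}{\ell_{j_k}}.
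\]
These deterministic bounds add up to at most $C\eps$ by time $t_1$, with $C$ independent of $\eps$. Adding the sum of the remaining bounds to $g_k$ gives a non-negative supermartingale. Hence $\P(\max_k g_k\geq\sqrt\eps)\leq C\sqrt\eps$. Between consecutive slices $j_k$, both curves move by $o(1)$ by Lemma \ref{lem:rays}(d). We conclude by letting $\eps$ tend to zero slowly enough with $r$.
\end{proof}

\subsection{The upper bound}

We first extend \eqref{eq:lln} from one starting point to an interval.

\begin{lemma}\label{lem:interval}
Fix $\eps>0$. In $\cH$, let $E_m$ be the event that some causal curve from the interval $[-2m,0]$ of slice $0$ to slice $m$ has proper time greater than $(\lambda+\eps)m$. Then $\P(E_m)\to0$.
\end{lemma}

\begin{proof}
The future of $o$ contains the interval $[-u_n,0]$ of slice $n$, where $u_n=-P_n^-(o)$. Since $u_{n+1}$ is a sum of $u_n+1$ copies of $\xi$, induction shows that $u_n$ has generating function $1/(1+n(1-s))$. Take $n=\lfloor\eps m/(2H)\rfloor$. Then $\P(u_n\geq2m)=(1+1/n)^{-2m}$ is bounded away from zero for large $m$.

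Suppose that $u_n\geq2m$ and that $E_m$ occurs in the independent copy of $\cH$ rooted at $P_n^+(o)$. Extend the curve backwards to $o$, and forwards to a vertex of the next slice. This gives
\[
\P(u_n\geq2m)\,\P(E_m)\leq\P\big(T_{n+m+1}^0>(\lambda+\eps)m\big).
\]
Since $\lambda n\leq\eps m/2$, the right side tends to zero by \eqref{eq:lln}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Fix $\eps>0$ and start the widths from $W_0=2m$. By \eqref{eq:width}, there is $C_0$ independent of $m$ such that $\|W_m/m+2\|_2\leq C_0$ in $\cH$. Choose $\beta$ with $e^{\beta\eps}=4C_0$, and then $m$ with $e^\beta\P(E_m)^{1/2}\leq1/2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:offspring}
\E_\cH\big[(W_m/m+2)\,e^{\beta\one_{E_m}}\big]\leq\tfrac32C_0.
\end{equation}

Now work on the cylinder. Cut each slice $j\in m\Z$ into closed arcs of between $m$ and $2m$ edges, in an $\cF_j$-measurable way. The \emph{successors} of an arc are the arcs of slice $j+m$ that meet its causal future. There are at most $W_m/m+2$ of them, where $W_m$ is computed from the right end of the arc. Call the arc \emph{bad} if $E_m$ occurs from its right end. By Lemma \ref{lem:local} and \eqref{eq:offspring}, for large $r$ the number of successors multiplied by $e^{\beta\one_{\mathrm{bad}}}$ has conditional mean at most $2C_0$.

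Consider the chains $A_0,\dots,A_n$ of successive arcs that start in a given slice. Conditioning one block at a time gives
\[
\E\sum_{A_0,\dots,A_n}\exp\big(\beta\,\#\{i<n:A_i\text{ is bad}\}\big)\leq Cr(2C_0)^n.
\]
So the probability that such a chain has at least $\eps n$ bad arcs among $A_0,\dots,A_{n-1}$ is at most $Cr2^{-n}$. Sum over the starting slice and over $n\geq\sqrt r$. With probability tending to one, no chain of such a length has that many bad arcs.

A causal curve follows a chain of arcs. It collects proper time at most $Hm$ in the block above a bad arc, and at most $(\lambda+\eps)m$ above any other arc. On the event just described, all pairs $x\preceq_r y$ with times in $J$ therefore satisfy
\[
\tau_r(x,y)\leq(\lambda+\eps+H\eps)\,r(t_y-t_x)+Hm(\sqrt r+2).
\]
Since $\eps$ is arbitrary, the proposition follows.
\end{proof}

\section{Properties of the Brownian spacetime}

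\subsection{Nets of diamonds and small cones}\label{sec:cones}

The first result gives a second intrinsic form of the convergence.

\begin{proposition}
Under the coupling of Theorem \ref{thm:main}, almost surely every compact set $A\subset I\times\T$ is covered, for each $\eps>0$, by finitely many diamonds of height at most $\eps$ with the following properties. For large $r$, the causal diamonds of $\cT_r$ with the same tips cover $A$, and $\preceq_r$ agrees with $\ll$ on pairs of distinct tips. On all pairs of tips, $r^{-1}\tau_r\to\lambda\tau$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:top} and the openness of $\ll$, there is a finite cover with rational tips. The discrete diamonds cover $A$ for large $r$ by Proposition \ref{prop:order} and compactness. Each $X_q^\pm(t)$ with $t>t_q$ has a density, so by Lemma \ref{lem:cone} pairs of distinct rational points almost surely avoid $\cN$. Theorem \ref{thm:main}(iii) gives the rest.
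\end{proof}

The next result shows that volumes grow quadratically and that the light cones remain random at small scales.

\begin{proposition}
For a fixed point $x$ of $\M_c(L)$, the variable $\eps^{-2}\vol\{y:0<\tau(x,y)\leq\eps\}$ converges in law as $\eps\to0$ to a variable $V$ with
\[
\E e^{-uV}=(\cosh\sqrt u)^{-2c},\qquad u\geq0.
\]
\end{proposition}

\begin{proof}
Let $G=X_x^+-X_x^-$. By Lemma \ref{lem:cone}, the volume is $\int_{t_x}^{t_x+\eps}L(t)\min(G(t),1)\,dt$. By \eqref{eq:gap}, the process $s\mapsto2L(t_x)G(t_x+\eps s)/\eps$ converges in law to the solution of $dZ=4c\,ds+2\sqrt Z\,dB$ with $Z_0=0$. Thus $V=\frac12\int_0^1Z_s\,ds$ for a squared Bessel process of dimension $4c$. Its Laplace transform is given in \cite[Section XI.1]{RY}.
\end{proof}

Since $\mathrm{Var}(V)/(\E V)^2=1/(3c)$, different speeds of light give different limits, even if time and volume are rescaled.

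\subsection{Hard multimers with finite variance}\label{sec:univ}

We recall the coding of $\mathcal G_n^\mu$ from \cite[Section 2.1]{BCS}. Let $(S_k)_{0\leq k\leq n}$ be a $\mu$-random walk from $0$, conditioned to stay non-negative and to end at $0$. Extend it periodically. A step with $S_k\geq S_{k-1}$ gives a vertical \emph{slit} $\{k\}\times[S_{k-1},S_k]$. A step with $S_k=S_{k-1}-1$ gives a vertex at $(k,S_k+\frac12)$, which we call $k$. Modulo $n$, these are all the vertices except the top and bottom ones. We have $u\preceq v$ if and only if a curve of non-increasing height goes from $v$ to a periodic copy of $u$ without meeting a slit.

Fix a vertex $v$. The region that such curves can reach from $v$ is bounded on each side by a staircase. It runs horizontally at a half-integer height until it meets a slit, and then passes just under that slit. By induction on the steps, the left staircase is at height at most $S_k-\frac12$ between the abscissae $k$ and $k+1$. So no vertex to the left of $v$ can be reached.

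Write the height of the right staircase just after the abscissa $v+k$ as $S_{v+k}-Z_k+\frac12$, and put $d_k=S_{v+k}-S_{v+k-1}$. Then $Z_0=0$ and
\begin{equation}\label{eq:Z}
Z_k=\begin{cases}
d_k+1&\text{if }Z_{k-1}\leq0<Z_{k-1}+d_k,\\
Z_{k-1}+d_k&\text{otherwise.}
\end{cases}
\end{equation}
In the first case we call $k$ a \emph{crossing}. The staircase never rises, so only the first copy of each vertex to the right of $v$ matters. Hence, if $v+k$ is a vertex and $0<k<n$,
\begin{equation}\label{eq:crit}
v+k\preceq v\iff Z_k\leq0.
\end{equation}

By the theorem of Harrison and Shepp \cite{HS}, for a Brownian motion $B$ the equation
\begin{equation}\label{eq:skew}
\mathsf Z_t=B_t+\tfrac13\Lambda_t,
\end{equation}
where $\Lambda$ is the symmetric local time of $\mathsf Z$ at zero, has a pathwise unique strong solution $\mathsf Z=\Psi(B)$. It is a skew Brownian motion whose excursions are positive with probability $2/3$.

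\begin{lemma}\label{lem:skew}
Let the $d_k$ be independent with law $\mu$, and let $\Sigma_k=d_1+\dots+d_k$. Divide time by $n$ and space by $\sigma\sqrt n$. Then $(\Sigma,Z)$ converges in law to $(B,\Psi(B))$.
\end{lemma}

\begin{proof}
The walk has no negative steps other than $-1$. Hence $Z$ visits zero between any two crossings, and the values of $(Z_{k-1},d_k)$ at successive crossings are i.i.d. Consider the expected number of visits of $\Sigma$ to $-i\leq0$ before it becomes positive. By time reversal, it equals the expected number of visits to $-i$ before the first visit to $-i-1$, which is $1/\mu_{-1}$ by recurrence. So at a crossing
\[
\P(Z_{k-1}=-i,\ d_k=d)=\mu_d/\mu_{-1},\qquad0\leq i<d.
\]
Given $d$, the variable $i+1$ is uniform on $\{1,\dots,d\}$. Its mean is therefore half that of $d+1$, and both are finite because $\sigma<\infty$.

Let $A_k$ and $A_k'$ be the sums of $i+1$ and of $d+1$ over the crossings up to time $k$. Let $M_k=\sum_{j\leq k}\one_{Z_{j-1}>0}\,d_j$. By \eqref{eq:Z},
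\[
Z=\Sigma+A,\qquad\max(Z,0)=M+A'.
\]
We have $\max_{k\leq n}|d_k|=o(\sqrt n)$ in probability. The rescaled martingales $\Sigma$ and $M$ are tight, and their limits are continuous martingales. Since $A'$ increases only when $Z_{k-1}\leq0$, the second identity gives
\[
0\leq A_k'-\max_{j\leq k}(-M_j)\leq1+\max_{j\leq k}|d_j|.
\]
So $A'$ is also tight after rescaling, with continuous limits. The law of large numbers then gives $\max_{k\leq n}|A_k'-2A_k|=o(\sqrt n)$ in probability.

In a subsequential limit we thus have $\mathsf Z=B+\mathsf A$ and $\max(\mathsf Z,0)=\mathsf M+2\mathsf A$. Here $B$ is a Brownian motion and $\mathsf M$ a continuous martingale in their joint filtration. The process $\mathsf A$ is continuous and increases only on the zero set of $\mathsf Z$. It follows that
\[
|\mathsf Z|=(2\mathsf M-B)+3\mathsf A.
\]
Comparison with Tanaka's formula gives $\Lambda=3\mathsf A$. Hence $\mathsf Z$ solves \eqref{eq:skew}.
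\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
The rescaled walk $S_{\lfloor n\cdot\rfloor}/(\sigma\sqrt n)$ converges in law to $\be$, see \cite{Du}. The conditioning has polynomially small probability, so by Hoeffding's inequality the down steps have density $\mu_{-1}$ in every macroscopic interval. Hence the times $v_i/n$ converge jointly with the walk to independent uniform variables $U_i$, independent of $\be$.

We next transfer Lemma \ref{lem:skew}. Let $N$ be the number of times in one period at which $S$ attains its minimum. Seen from a uniform time, $S$ has the law of a random walk bridge biased by $N\geq1$. The variable $N$ is tight. Indeed, it is the length of the rightmost branch of the conditioned Galton--Watson tree coded by $S$, and this branch is finite in the local limit of these trees \cite{Ja}. Replacing the uniform time by a uniform vertex multiplies the density by a bounded factor, on the event that there are at least $\mu_{-1}n/2$ vertices. Finally, by the local limit theorem, the first $(1-\eps)n$ steps of the bridge have a bounded density with respect to the free walk.

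Thus, outside an event of arbitrarily small probability, the law of the $(1-\eps)n$ steps after $v_i$ is at most a constant times the free law. Let $Z^i$ be the process \eqref{eq:Z} started from $v_i$. By Lemma \ref{lem:skew}, the rescaled processes $Z^i$ are tight on $[0,1)$, and in every joint limit they are equal to
\[
\mathsf Z^i=\Psi\big(\be(U_i+\cdot)-\be(U_i)\big),
\]
with $\be$ extended periodically. For $j\neq i$, the time $\{U_j-U_i\}$ is uniform and independent of $\mathsf Z^i$, so it is almost surely not a zero of $\mathsf Z^i$. By \eqref{eq:crit}, the variables in the theorem converge in law to
\[
\Big(\big(\one_{\mathsf Z^j(\{U_i-U_j\})<0}\big)_{i\neq j},\ \big(\sqrt2\,\be(U_i)\big)_i\Big).
\]
This law does not depend on $\mu$.

To identify it, take $\mu=\frac12(\delta_{-1}+\delta_1)$. Then $\mathcal G_{2n}^\mu$ is the graph of non-horizontal edges of $\cT^{(n)}$, see \cite[Section 1.3]{BCS}. For $H=1/2$ the rays from a vertex follow the maps $P^\pm$, so its order is the causal order of $\cT^{(n)}$ restricted to vertices. The vertices are equally spaced on each slice, so their empirical measure converges weakly to $\vol$. Theorem \ref{thm:main}(iii), applied as in Corollary \ref{cor:sphere}, identifies the limit with a sample from $\M_{1/2}$.

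It remains to compute $\P(x_2\ll x_1)$. Let $\mathsf p_t$ be the heat kernel and let $f_a$ be the density of the Brownian hitting time of $a>0$. In \eqref{eq:skew}, the pair $(|\mathsf Z_t|,\Lambda_t)$ has density $2f_{z+l}(t)$ at $(z,l)\in\R_+^2$, by L\'evy's theorem. The sign of $\mathsf Z_t$ is independent of this pair. It is negative with probability $1/3$, and then $B_t=-z-l/3$. By Vervaat's theorem, the process driving $\mathsf Z^1$ is a Brownian bridge. Using $\int_0^1f_a(t)\,\mathsf p_{1-t}(a')\,dt=\mathsf p_1(a+a')$ for $a,a'>0$, we get
\begin{align*}
\P(x_2\ll x_1)&=\frac23\int_{\R_+^2}\int_0^1f_{z+l}(t)\,\frac{\mathsf p_{1-t}(z+l/3)}{\mathsf p_1(0)}\,dt\,dz\,dl\\
&=\frac23\int_{\R_+^2}e^{-(2z+4l/3)^2/2}\,dz\,dl=\frac23\cdot\frac38=\frac14.
\end{align*}
Adding the probability of the reverse relation gives $1/2$.
\end{proof}

\end{document}
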